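\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hdim}{H.dim}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\SL}{SL}

\title[Hausdorff dimension of nonergodic directions]
{Hausdorff dimension of nonergodic directions on torus covers
and on typical translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every branched cover of a flat torus, the nonergodic directions form a
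set of Hausdorff dimension $0$ or $1/2$. The value $1/2$ occurs as soon as
one nonergodic direction has Diophantine slope. The dimension is also $1/2$
for almost every surface in every stratum of Abelian differentials of genus
at least two. Both results are proved by counting shears that bring a
surface back near its starting point.
\end{abstract}
\maketitle

\section{Introduction}

The billiard in a rational polygon unfolds to the straight-line flow on a
translation surface $X$. Write $\NE(X)$ for the set of directions in which
this flow is not ergodic for the normalized area $\mu$. For every
translation surface this set is null \cite{KMS}, and Masur \cite{Ma2}
proved that $\Hdim\NE(X)\le1/2$.

Cheung \cite{Ch} showed that the bound is attained by the table
$Q_\lambda$, which consists of two unit squares separated by a wall with a
gap of length $\lambda$ at one end. His hypothesis is that $\lambda$ is
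\emph{Diophantine}, that is, irrational and not Liouville. The surface of
$Q_\lambda$ is a double cover of a torus with two branch points. We allow
any degree, any monodromy and any finite set of branch points. After a
linear change of coordinates the torus is $T=\R^2/\Z^2$.

\begin{definition}[Chains]
A \emph{chain} on a branched cover $X$ of $T$ is a sequence of primitive
vectors $v_k\in\Z^2$ and measurable sets $A_k\subset X$ such that
\begin{itemize}
\item[(a)] $A_k$ is a union of closed leaves in the direction $v_k$;
\item[(b)] $v_k\times v_{k+1}\ne0$, and $\log|v_k|\le b^k$ for some
constant $b$;
\item[(c)] $\sum\mu(A_k\triangle A_{k+1})<\infty$ and $0<\lim\mu(A_k)<1$.
\end{itemize}
\end{definition}

\begin{theorem}\label{T1}
If $X$ is a connected finite branched cover of $T$, then $\Hdim\NE(X)$ is
$0$ or $1/2$. More precisely, the following are equivalent:
\begin{itemize}
\item[(i)] $\Hdim\NE(X)>0$;
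\item[(ii)] some direction in $\NE(X)$ has Diophantine slope;
\item[(iii)] $X$ has a chain;
\item[(iv)] $\Hdim\NE(X)=1/2$.
\end{itemize}
\end{theorem}

The direction in (ii) need not be minimal. The surface of $Q_\lambda$
splits into two slit tori along the vector $(\lambda,2)$
\cite[Lemma~2.1]{Ch}, so Cheung's theorem follows at once.
Theorem~\ref{T1} applies to every table tiled by unit squares and carrying
finitely many walls along the grid lines, wherever the walls end. Here is
one example.

\begin{corollary}[Corridors]\label{C:corr}
Consider a row of unit squares separated by walls, each with a gap at the
bottom. If at least one gap has Diophantine length, then the nonergodic
directions have Hausdorff dimension $1/2$.
\end{corollary}

The study of $Q_\lambda$ goes back to Veech \cite{V1}. Boshernitzan showed
in the appendix to \cite{Ch} that the dimension is $0$ for a residual set
of $\lambda$. Cheung, Hubert and Masur \cite{CHM} proved the dichotomy for
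$Q_\lambda$: for irrational $\lambda$ the value is $1/2$ exactly when
$\sum(\log\log q_{k+1})/q_k<\infty$, where $q_k$ are the denominators of
the convergents. Wei \cite{W1} extended this to double covers along a slit
in any direction; the dimension zero half is also due to Huang (see
\cite{W1}). These results concern degree two and two branch points, and in
that case their criterion is more explicit than (iii). In a related
direction, Wei and Yang \cite{WY} obtained dimension $1/2$ for the
non-Veech eigenforms of nonsquare discriminant in genus two.

The paper \cite{Ch} asks for number-theoretic conditions that give
dimension $1/2$ for other billiards. Call points $z_1,\dots,z_d\in T$
\emph{Diophantine} if there is $C$ such that, for every $\xi\in\Z^d$, the
point $\sum\xi_iz_i$ is either $0$ or at distance at least $(2|\xi|)^{-C}$
from $0$. This holds for almost all points and for all points with
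algebraic coordinates.

\begin{theorem}\label{T2}
Let $X$ be as in Theorem~\ref{T1}, with Diophantine branch points. Then
either every irrational direction is ergodic, or $\Hdim\NE(X)=1/2$.
\end{theorem}

The method also shows that Masur's bound is attained almost everywhere.

\begin{theorem}\label{T3}
Let $\cH$ be any connected component of a stratum of Abelian differentials
of genus at least two. Then $\Hdim\NE(X)=1/2$ for Masur--Veech almost every
$X\in\cH$.
\end{theorem}

Masur and Smillie \cite{MS} proved that the dimension is almost everywhere
a positive constant. The value $1/2$ was obtained by Athreya and Chaika
\cite{AC} for $\cH(2)$, by Chaika and Masur \cite{CM} for the hyperelliptic
components, and by Wei \cite{W2} for one further component of
$\cH(g-1,g-1)$ in each genus $g\ge3$. We do not know whether the dichotomy
of Theorem~\ref{T1} holds for every translation surface.

\medskip
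\emph{Counting returns.}
As in \cite{MS} and \cite{Ch}, an invariant set is built as a limit of sets
with summable symmetric differences. We obtain many such sequences from
one, by inserting long shears that bring the surface back near itself. For
a typical surface, Poincar\'e recurrence supplies enough returns. For a
given torus cover, the returns must become closer and closer, and this
leads to a counting problem for $\SL_2(\Z)$ acting on $T^d$. It is solved
in Theorem~\ref{T4} with no Diophantine hypothesis.

\medskip
\emph{Outline.}
Section~\ref{S:cantor} gives the lower bound on dimension used throughout.
Theorem~\ref{T1} is proved in Section~\ref{S:chains} assuming
Theorem~\ref{T4}, whose proof occupies Section~\ref{S:count}.
Theorem~\ref{T2} is proved in Section~\ref{S:dioph}. Theorem~\ref{T3} is
proved in Section~\ref{S:typical}, which depends only on
Section~\ref{S:cantor}.

\section{Cantor sets of nonergodic directions}\label{S:cantor}

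In this section $X$ is any translation surface. Directions are lines, and
their distance is the angle between them. For $w\in\R^2$ let
$\phi_w:X\to X$ be straight-line motion by $w$. It is defined almost
everywhere and preserves $\mu$. Let
\[
\tau_w^t(p)=p+t\,(w\times p)\,w
\]
be the shear along $w$. We write $|h|$ for the operator norm of a matrix.

\begin{definition}[Itineraries]
Fix numbers $K_j\ge1$ and $6\le Y_1\le Y_2\le\cdots$. An \emph{itinerary}
is a sequence $(w_j,t_j)$ such that $1\le|w_j|\le Y_j$, the angle between
$w_j$ and $w_{j+1}$ is at least $Y_j^{-2}$, and $t_j$ is a nonzero integer
multiple of $Y_j^3$ with $|t_j|\le K_j$. Put
\[
h_j=\tau_{w_j}^{t_j}\cdots\tau_{w_1}^{t_1},\qquad
u_j=h_j^{-1}w_j=h_{j-1}^{-1}w_j,\qquad
\Lambda_j=\prod_{i\le j}K_iY_i^3 .
\]
The itinerary is \emph{good} if there are sets $A_j\subset X$, invariant in
the direction $u_j$, that converge in measure to a set $A$ with
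$0<\mu(A)<1$. A \emph{limit direction} is an accumulation point of the
directions $u_j$.
\end{definition}

Note that $|h_j|\le\Lambda_j$. The first lemma is a form of
\cite[Theorem~2.1]{MS}.

\begin{lemma}[Good itineraries have nonergodic limits]\label{L:limit}
Every limit direction of a good itinerary lies in $\NE(X)$.
\end{lemma}

\begin{proof}
Suppose $\theta_j=u_j/|u_j|\to\theta$ along a subsequence. For fixed $t$ we
have $\phi_{t\theta_j}\to\phi_{t\theta}$ almost everywhere. So
$f\circ\phi_{t\theta_j}\to f\circ\phi_{t\theta}$ in $L^1$ for continuous
$f$, and hence for all $f\in L^1$. Since
$\|1_A\circ\phi_{t\theta_j}-1_A\|_1\le2\mu(A\triangle A_j)$, the set $A$ is
invariant in the direction $\theta$.
\end{proof}

\begin{lemma}[Limit directions are far apart]\label{L:apart}
Suppose two itineraries have the same $w_1,t_1,\dots,t_{j-1},w_j$ but
different $t_j$. Then their limit directions are at least $\Lambda_j^{-2}$
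apart.
\end{lemma}

\begin{proof}
Let $I_j$ be the closed arc of radius $Y_j^{-2}/4$ about $w_j$. Use the
cotangent $c(p)=(w_j\cdot p)/(w_j\times p)$ as a coordinate on directions.
On $I_{j+1}$ we have $|c|\le2Y_j^2$, and $\tau_{w_j}^{-t_j}$ subtracts
$t_j|w_j|^2$ from $c$. As $Y_j^3-2Y_j^2\ge4Y_j^2$, this shear maps
$I_{j+1}$ into $I_j$. Thus the arcs $h_j^{-1}I_{j+1}$ are nested, and they
contain the limit directions.

Apply $h_{j-1}$ to a limit direction of each itinerary. The resulting
coordinates $c,c'$ differ by at least $Y_j^3-4Y_j^2\ge1$, and
$\sqrt{1+c^2}$ and $\sqrt{1+c'^2}$ are at most $K_jY_j^3$. So the sine of
the angle between them is at least $(K_jY_j^3)^{-2}$. Applying
$h_{j-1}^{-1}$ multiplies the sine by at least $|h_{j-1}|^{-2}$.
\end{proof}

\begin{proposition}[Enough itineraries give a lower bound]\label{P:dim}
Let $\mathcal G$ be a family of good itineraries in which $w_j$ is
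determined by $t_1,\dots,t_{j-1}$. Suppose $\mathcal G$ carries a nonzero
finite measure that gives each prefix $(t_1,\dots,t_j)$ mass
$O(\Lambda_{j+1}^{-2s})$. Then $\Hdim\NE(X)\ge s$.
\end{proposition}

\begin{proof}
Cover $\NE(X)$ by short arcs of lengths $r_i$. Every itinerary in
$\mathcal G$ has a limit direction in one of them, by Lemma~\ref{L:limit}.
If $\Lambda_{j+1}^{-2}\le r_i<\Lambda_j^{-2}$, then the itineraries with a
limit direction in the $i$th arc share a prefix of length $j$, by
Lemma~\ref{L:apart}. That prefix has mass $O(r_i^s)$. Hence $\sum r_i^s$ is
bounded away from zero.
\end{proof}

\section{Chains on torus covers}\label{S:chains}

Let $\pi:X\to T$ be a connected cover, unbranched outside $d\ge1$ distinct
points. Fix lifts $z_1,\dots,z_d\in\R^2$ of these points and let $Z$ be the
matrix with these columns. Fix an even multiple $D$ of $(\deg\pi)!$. If
$v\in\Z^2$ is primitive, then $\phi_{Dv}$ is the identity.

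In Theorem~\ref{T1}, (iv) implies (i) trivially. Also (i) implies (ii),
because rational and Liouville numbers form a set of dimension zero. We
prove the other two implications.

\subsection{From a Diophantine direction to a chain}
For double covers with two branch points, Cheung and Eskin \cite{CE} showed
that nonergodicity forces summable area exchange; see \cite{GP} for related
results on step functions. We argue differently, and use only a sparse set
of convergents.

Let $\theta$ be a unit vector of irrational slope. Let $f=1_A$, where $A$
is invariant in the direction $\theta$ and $0<\mu(A)<1$. Define the
transverse averages
\[
F_s=\int_0^1f\circ\phi_{ts\theta^\perp}\,dt .
\]
Then $F_s\to f$ in $L^2$ as $s\to0$. The following is a standard square
function estimate; compare \cite{JOR}.

\begin{lemma}[Transverse averages vary slowly]\label{L:square}
If $0<|s_{j+1}|\le|s_j|$ and $|s_{j+2}|\le|s_j|/2$ for all $j$, then
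$\sum\|F_{2s_j}-F_{s_j}\|_2^2$ and $\sum\|F_{s_{j+1}}-F_{s_j}\|_2^2$ are
bounded by an absolute constant.
\end{lemma}

\begin{proof}
Apply the spectral theorem to the flow $\phi_{t\theta^\perp}$. The average
$F_s$ corresponds to the multiplier $(e^{is\omega}-1)/(is\omega)$. This
differs from the indicator of $\{|s\omega|\le1\}$ by at most
$2\min(|s\omega|,|s\omega|^{-1})$. The squares of these errors have bounded
sum over $j$, uniformly in $\omega$. For each $\omega$, the indicators
being compared differ for a bounded number of $j$.
\end{proof}

Let $v_n\in\Z^2$ be the vectors given by the convergents of the slope, with
denominators $q_n$, and put $r_n=v_n\cdot\theta^\perp$. Recall that
$|v_n|\asymp q_n$, that $|r_n|\asymp1/q_{n+1}$ decreases, and that
$|r_{n+2}|\le|r_n|/2$. Let $f_n$ be the average of $f$ over closed leaves
in the direction $v_n$. It is constant on each cylinder in that direction,
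since the flow along $\theta$ carries one leaf of the cylinder onto any
other.

\begin{lemma}[Leaf averages are transverse averages]\label{L:leaf}
For every integer $J\ge1$, with $s=Dr_n/J$,
\[
\|f_n-F_s\|_1\le(J-1)\|F_{2s}-F_s\|_2+O\Big(\frac{q_n}{Jq_{n+1}}\Big).
\]
In particular $f_n\to f$ in $L^1$.
\end{lemma}

\begin{proof}
We have $\phi_{w+w'}=\phi_w\phi_{w'}$ unless the triangle formed by the two
paths contains a branch point. The exceptional set has measure at most
$d|w\times w'|$. Put $G_\ell=\int_0^1f\circ\phi_{t\ell v_n}\,dt$. By the
invariance of $f$,
\[
\|G_\ell-F_{\ell r_n}\|_1=O(\ell^2q_n/q_{n+1}).
\]
Take $\ell=D/J$. Then $f_n=G_D$ is the mean of the functions
$G_\ell\circ\phi_{i\ell v_n}$ over $0\le i<J$, and
$G_\ell\circ\phi_{\ell v_n}-G_\ell=2(G_{2\ell}-G_\ell)$. Hence
$\|f_n-G_\ell\|_1\le(J-1)\|G_{2\ell}-G_\ell\|_1$, and the inequality
follows. For the last claim let $n\to\infty$ and then $J\to\infty$.
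\end{proof}

\begin{proof}[Proof that {\rm(ii)} implies {\rm(iii)}]
If the slope is Diophantine, there is $b\ge2$ with $q_{n+1}\le q_n^b$ for
large $n$. For large $k$, let $I_k$ be the set of $n$ for which
$[q_n,q_{n+1}]$ meets $[\exp b^{3k},\exp b^{3k+1}]$. Then
\begin{equation}\label{E:window}
\exp b^{3k}\le q_{n+1}\le\exp b^{3k+2}\qquad(n\in I_k).
\end{equation}
If $\#I_k<k^8$, some $n\in I_k$ has $q_{n+1}/q_n\ge k^2$, and we take
$J=1$. Otherwise we take $J=k^2$, and Lemma~\ref{L:square} gives $n\in I_k$
with $\|F_{2s}-F_s\|_2=O(k^{-4})$ for $s=Dr_n/J$. In both cases
Lemma~\ref{L:leaf} yields $n_k\in I_k$ and $s_k$ such that $g_k=f_{n_k}$
satisfies
\[
\|g_k-F_{s_k}\|_2^2\le\|g_k-F_{s_k}\|_1=O(k^{-2}).
\]
By \eqref{E:window}, the $n_k$ increase and $|s_{k+1}|\le|s_k|/2$. So
Lemma~\ref{L:square} gives $\sum\|g_{k+1}-g_k\|_2^2<\infty$.

Put $A_k=\{g_k>1/2\}$ and $B_k=\{1/4\le g_k\le3/4\}$. The leaves in the
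direction $v_{n_{k+1}}$ through the $z_i$ cut $T$ into annuli, one of which
has area at least $1/d$. Call it $W$. Each cylinder over $W$ has measure at
least $1/(dD)$. Since $g_{k+1}\to1_A$, for large $k$ the value of $g_{k+1}$
on each of them is within $1/8$ of $0$ or $1$.

Every closed leaf in the direction $v_{n_k}$ spends a proportion
$\operatorname{area}(W)$ of its length over $W$. Thus $B_k\cap\pi^{-1}W$
has measure at least $\mu(B_k)/d$, and $|g_{k+1}-g_k|\ge1/8$ on it. On
$(A_k\triangle A_{k+1})\setminus B_k$ we have $|g_{k+1}-g_k|\ge1/4$.
Therefore
\[
\mu(A_k\triangle A_{k+1})\le(64d+16)\|g_{k+1}-g_k\|_2^2 .
\]
Since $A_k\to A$, the sequence $(v_{n_k},A_k)$ is a chain.
\end{proof}

\subsection{Shears and branch points}
For $h\in\SL_2(\Z)$, the surface $hX$ is the cover $h\pi:X\to T$. Its
leaves in the direction $v$ are the leaves of $X$ in the direction
$h^{-1}v$.

\begin{lemma}[Shears slide the branch points]\label{L:slide}
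Let $v$ be primitive and $\tau=\tau_v^t$ with $t\in D\Z$. Suppose
$\tau z_i\equiv z_i'\pmod{D\Z^2}$ and $|z_i'-z_i|<1/|v|$ for all $i$. Then
$\tau\pi$ is isomorphic to the cover obtained from $\pi$ by sliding each
$z_i$ along the segment to $z_i'$. If $\Omega\subset T$ contains these
segments, then $\pi$ and $\tau\pi$ are isomorphic over $T\setminus\Omega$,
by a map that preserves each leaf in the direction $v$ whose projection
misses $\Omega$.
\end{lemma}

\begin{proof}
Put $s(p)=v\times p$, which is preserved by $\tau$. Then $s(z_i'-z_i)$ lies
in $D\Z\cap(-1,1)$ and so vanishes. Hence $z_i'=z_i+\psi_iv$, where
$|\psi_i|<1$ and $\psi_i\equiv t\,s(z_i)\pmod D$. In particular $\psi_i$
depends only on $s(z_i)$ modulo $1$. Choose a continuous $1$-periodic
function $\psi$ with $\psi(s(z_i))=\psi_i$. The homeomorphisms
$\Phi_u(p)=p+u\,\psi(s(p))\,v$ of $T$, for $0\le u\le1$, perform the
sliding.

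Define $\Psi:X\to X$ by flowing along $v$ for time $ts-\psi(s)$ on each
regular leaf with coordinate $s$. This time is well defined modulo $D$. It
tends to $0$ modulo $D$ at the leaves over the $z_i$, so $\Psi$ extends to
a homeomorphism. We have $\Phi_1\pi\Psi=\tau\pi$, which is the first claim.

For $p\notin\Omega$, the path $u\mapsto\Phi_u^{-1}(p)$ avoids the $z_i$.
Lifting these paths identifies $\pi$ with $\Phi_1\pi$ over
$T\setminus\Omega$. Both this map and $\Psi$ move points along leaves.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:corr} assuming Theorem~\ref{T1}]
A gap of length $\lambda$ unfolds to two saddle connections that separate
$X$ and lie over one segment joining two branch points. After rescaling and
rotating, their holonomy is $(\lambda,0)$. By Dirichlet's theorem there are
arbitrarily large $t\in D\Z$ for which $\tau=\tau_{(0,1)}^t$ moves all the
$z_i$ as little as we wish modulo $D\Z^2$. By Lemma~\ref{L:slide}, the two
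saddle connections persist on $\tau X$ and still separate it. Their common
holonomy is $\tau(\lambda,0)+(0,n)$ for an integer $n\ne0$. So
$(\lambda,n)$ is a nonergodic direction on $X$, and (ii) holds if $\lambda$
is Diophantine.
\end{proof}

\subsection{From a chain to dimension $1/2$}
Let $\T=\R/\Z$, and let $\cZ$ be the group of $2\times d$ matrices over
$\T$. Integer $2\times2$ matrices act on $\cZ$ on the left. For
$\xi\in\Z^d$ we have $z\xi\in\T^2$. Write $|\xi|$ for the maximum norm, and
$\|\cdot\|$ for the largest distance from an entry to $\Z$. For a
\emph{word} $a=(a_1,\dots,a_M)\in\Z^M$, put $W_j=E_j\cdots E_1$, where
\[
E_j=\begin{pmatrix}1&a_j\\0&1\end{pmatrix}\quad(j\text{ odd}),\qquad
E_j=\begin{pmatrix}1&0\\a_j&1\end{pmatrix}\quad(j\text{ even}).
\]

\begin{definition}[Adapted moduli]
A positive even integer $m$ is \emph{$\eps$-adapted} to $z\in\cZ$ if, for
every $\xi\in\Z^d$ with $|\xi|\le\eps^{-2}$, the order of $z\xi$ either
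divides $m$ or exceeds $(m/\eps)^{80d}$. Infinite order is allowed.
\end{definition}

\begin{lemma}[Adapted moduli exist]\label{L:adapt}
There is $C_0=C_0(d)$ with the following property. For $0<\eps<1/2$,
$z\in\cZ$ and a positive even $n\le1/\eps$, some multiple
$m\le\eps^{-C_0}$ of $n$ is $\eps$-adapted to every point within
$\eps^{C_0}$ of $z$.
\end{lemma}

The next theorem says that a return can be improved in many ways without
first moving far away.

\begin{theorem}\label{T4}
For each even $M\ge72$ there is $C=C(M,d)$ with the following property. Let
$1/H\le\eps\le1/C$, $L\ge H^C$ and $z\in\cZ$. Let $e,m,N\le H$ be positive
integers, with $m$ being $\eps$-adapted to every point within $1/H$ of
$ez$. Then there is an integer $K$ with $L\le K^M\le L^{6\cdot5^d}$ such
that, whenever $g\in\SL_2(\Z)$ satisfies
\[
|g|\le L,\qquad g\equiv I\pmod{m^2},\qquad\|e(gz-z)\|\le\eps,
\]
at least $H^{-C}K^M$ words $a\in(m\Z\cap[1,K])^M$ satisfy
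\[
\|e(W_jgz-z)\|\le C\eps\quad(j\le M),\qquad
\|W_Mgz-z\|\le1/H,\qquad W_Mg\equiv I\pmod N.
\]
\end{theorem}

\begin{proof}[Proof that {\rm(iii)} implies {\rm(iv)}, assuming
Lemma~\ref{L:adapt} and Theorem~\ref{T4}]
Let $(v_i,A_i)$ be a chain and let $0<\delta<1$. We build itineraries in
stages $k\ge k_0$. Stage $k$ consists of $M$ shears, alternately along
$v_{2k}$ and $v_{2k+1}$. The parameters $K$ and $Y$ are constant during a
stage, and we index them by $k$.

\emph{Parameters.}
Choose an integer $\beta\ge2$ so that $Y_k=2^{\beta^k}\ge|v_i|$ for
$i\le2k+3$ and $k\ge1$. Fix an even $M\ge\max(72,6\cdot5^d\beta/\delta)$.
Let $P_k$ be the integer matrix of the map
$p\mapsto(v_{2k+1}\times p,\,v_{2k}\times p)$, and let
$\Delta_k=|\det P_k|\le Y_k^2$. Then $P_k^{-1}E_jP_k$ is the shear with
exponent $\pm a_j/\Delta_k$ along $v_{2k}$ ($j$ odd) or $v_{2k+1}$ ($j$
even). Put
\[
z^{(k)}=\frac{P_kZ}{D\Delta_k\Delta_{k+1}}\bmod1,\qquad
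e_k=\Delta_{k+1},\qquad\eps_k=Y_k^{-10}.
\]
Let $m_k$ be the multiple of $D\Delta_kY_k^3$ that Lemma~\ref{L:adapt}
gives for $e_kz^{(k)}$ and $\eps_k$. Put
$N_k=\Delta_k\Delta_{k+1}m_{k+1}^2$. Let $H_k$ be a fixed power of $Y_k$
exceeding $\eps_k^{-C_0}$, $N_k$ and $Y_{k+1}^{20}$.

Take $k_0$ large, and then a large constant $\Lambda_*$. If $j$ shears
precede stage $k$, put $L_k=(\Lambda_*\Lambda_j)^\beta$, and let $K_k$ be
given by Theorem~\ref{T4} for these data. Since $K_k^M\ge L_k$, we have
$L_{k+1}\ge L_k^\beta$, while $H_{k+1}=H_k^\beta$. So $\log L_k/\log H_k$
does not decrease, and we make it large by the choice of $\Lambda_*$. Then
the theorem applies at every stage, and
\begin{equation}\label{E:sizes}
Y_k^3\le H_k^C\le K_k^\delta,\qquad K_k\le(\Lambda_*\Lambda_j)^\delta .
\end{equation}

\emph{The induction.}
We arrange that the product $h$ of the shears before stage $k$ satisfies
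\begin{equation}\label{E:inv}
h\equiv I\pmod{\Delta_km_k^2},\qquad
\Big\|\frac{hZ-Z}{D\Delta_k}\Big\|\le\frac{\eps_k}{2Y_k}.
\end{equation}
This holds at the start, when $h=I$. Given \eqref{E:inv}, the matrix
$g=P_khP_k^{-1}$ is integral and congruent to $I$ modulo $m_k^2$. Also
$\|e_k(gz^{(k)}-z^{(k)})\|\le\eps_k$ and $|g|\le2Y_k^2\Lambda_j\le L_k$.
Choose uniformly at random one of the words that Theorem~\ref{T4} provides.
Its shears have exponents that are nonzero multiples of $DY_k^3$, of size
at most $K_k$.

Multiply the estimates of Theorem~\ref{T4} by the integer matrix
$\Delta_kP_k^{-1}$. For the product $h'=P_k^{-1}W_MgP_k$ at the end of the
stage we get
\[
\Big\|\frac{h'Z-Z}{D\Delta_{k+1}}\Big\|\le\frac{2Y_k}{H_k}.
\]
Moreover $h'\equiv I$ modulo $N_k/\Delta_k$. So \eqref{E:inv} holds for
$k+1$. For every product $h_j$ reached during the stage we get
\begin{equation}\label{E:near}
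\|(h_jZ-Z)/D\|=O(Y_k^{-9}).
\end{equation}

\emph{The itineraries are good.}
Let $\Omega_k\subset T$ be the union of the disjoint open discs of radius
$Y_k^{-2}$ about the $z_i$. By \eqref{E:near} and Lemma~\ref{L:slide},
applied to $h_{j-1}\pi$, we obtain inductively isomorphisms $\iota_j$ from
$\pi$ to $h_j\pi$ over $T\setminus\Omega_k$. At the end of the stage both
covers are unbranched outside $\Omega_{k+1}$, so the isomorphism extends
over $T\setminus\Omega_{k+1}$.

Suppose step $j$ is a shear along $v_i$ in stage $k$. Remove from $A_i$ the
leaves whose projections meet $\Omega_k$, and call the rest $A_i^\circ$.
The measure removed is at most $2d/Y_k$. By Lemma~\ref{L:slide},
\[
A_j':=\iota_{j-1}(A_i^\circ)=\iota_j(A_i^\circ),
\]
and this set is invariant in the direction $u_j$. If the next shear is
along $v_{i'}$, then $|i-i'|=1$. Comparing the two sets through the
area-preserving map $\iota_j$ gives
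\[
\mu(A_j'\triangle A_{j+1}')\le\mu(A_i\triangle A_{i'})+4d/Y_k .
\]
Each pair $\{i,i'\}$ occurs at most $M$ times, so these numbers are
summable. Also $\lim\mu(A_j')=\lim\mu(A_i)\in(0,1)$.

\emph{Dimension.}
Given the earlier stages, any choice of the first $i\ge1$ letters of stage
$k$ has probability at most $H_k^CK_k^{-i}\le K_k^{-(1-\delta)i}$. By
\eqref{E:sizes}, a prefix of length $j$ therefore has probability at most
$\Lambda_j^{-(1-\delta)/(1+\delta)}$, and
$\Lambda_{j+1}=O(\Lambda_j^{1+2\delta})$. Proposition~\ref{P:dim} gives
\[
\Hdim\NE(X)\ge\frac{1-\delta}{2(1+\delta)(1+2\delta)}.
\]
Let $\delta\to0$ and apply Masur's upper bound.
\end{proof}

\section{Counting returns}\label{S:count}

We prove Lemma~\ref{L:adapt} and Theorem~\ref{T4}. For a subspace
$V\subset\Q^d$, let $S\subset\T^d$ be the connected subtorus annihilated by
$V\cap\Z^d$. If $w\in\cZ$ has rows $x_0,x_1$, then $W_jw$ has rows $x_j$
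and $x_{j+1}$, with the even index on top, where
\begin{equation}\label{E:rec}
x_{j+1}=x_{j-1}+a_jx_j .
\end{equation}
We first move $z$ slightly so that its rows are torsion modulo some $S$ and
satisfy no further relation of small height. We then solve the problem
modulo $S$, and finally lift the solution to $\T^d$.

For small $\eta$, periodizing a rescaled autocorrelation of a smooth bump
gives a function $\varphi_\eta\ge0$ on $\T^d$, supported in
$\{\|x\|\le\eta\}$, with
\begin{equation}\label{E:bump}
\hat\varphi_\eta\ge0,\qquad\hat\varphi_\eta(0)=1,\qquad
\sum_\xi\hat\varphi_\eta(\xi)=O(\eta^{-d}),\qquad
\sum_{|\xi|>\eta^{-2}}\hat\varphi_\eta(\xi)=O(\eta^{d+1}).
\end{equation}

\subsection{Rational relations}
The next lemma is in the spirit of the factorization theorem of \cite{GT}.

\begin{lemma}[Relations are exact or far from holding]\label{L:reg}
For each $c\ge1$ there is $C=C(c,d)$ with the following property. Let
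$z\in\cZ$, $H\ge2$ and $R\ge H^C$, and let $n\le H$ be a positive integer.
Then there are $U\in[R,R^{5^d}]$, a multiple $Q\le H^C$ of $n$, a subspace
$V\subset\Q^d$ and $\tilde z\in\cZ$ with $\|\tilde z-z\|\le U^{-4}$, such
that
\begin{itemize}
\item[(a)] the rows of $Q\tilde z$ lie in $S$;
\item[(b)] $\|qz\xi\|\ge1/U$ whenever $\xi\in\Z^d\setminus V$,
$|\xi|\le H$ and $1\le q\le(QH)^c$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $U=R^{5^d}$, $Q=n$, $V=0$ and $\tilde z=z$. Suppose (b) fails
for the $r$th time, at $(\xi_r,q_r)$. Add $\xi_r$ to $V$. Let $\Delta$ be a
nonzero $r\times r$ minor of $(\xi_1,\dots,\xi_r)$, and reset
$Q=n|\Delta|q_1\cdots q_r$.

We have $\|q_iz\xi_i\|<1/U$ for all $i\le r$. By Cramer's rule there is
$\tilde z$ within $H^{O(1)}/U$ of $z$ with $q_i\tilde z\xi_i=0$ for all
$i\le r$. Cramer's rule also gives $\Delta(V\cap\Z^d)\subset\sum\Z\xi_i$,
so (a) holds. Now replace $U$ by $U^{1/5}$. If $C$ is large, then
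$\|\tilde z-z\|\le U^{-4}$ for the new $U$.

Each step raises $\dim V$, so there are at most $d$ steps. Throughout, $Q$
is at most a power of $H$ depending only on $c$ and $d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:adapt}]
Apply Lemma~\ref{L:reg} with $H=\eps^{-2}$, $c=80d$ and $R$ a large fixed
power of $H$. Put $m=Q$ and take $C_0$ large. Suppose
$\|z'-z\|\le\eps^{C_0}$, $|\xi|\le H$, and $z'\xi$ has order $q\le(mH)^c$.
Then $\|qz\xi\|\le qdH\eps^{C_0}<1/U$, so $\xi\in V$. Hence
\[
\|mz'\xi\|\le mdH(U^{-4}+\eps^{C_0})<1/q .
\]
As $mz'\xi$ is killed by $q$, it is zero.
\end{proof}

\subsection{The problem modulo $S$}
Write $\|x\|_S$ for the distance from $x$ to $S$.

\begin{lemma}[Eight small steps close up]\label{L:eight}
Let $\eps$ be small in terms of $d$, and let $m$ be $\eps$-adapted to $z$.
Let $Q$ be a multiple of $m$ such that the rows of $Qz$ lie in $S$. Suppose
$g\in\SL_2(\Z)$, $g\equiv I\pmod{m^2}$ and $\|gz-z\|\le2\eps$. Then there
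is a word $a\in(m\Z)^8$ with $W_8g\equiv I\pmod Q$ such that the rows of
$W_jgz-z$ are within $4\eps$ of $S$ for all $j\le8$.
\end{lemma}

\begin{proof}
Call a probability measure $\nu$ on $\Z/Q$ or $(\Z/Q)^2$ \emph{spread} if
its Fourier coefficient at each character of order $q$ is $O(q^{-1/3})$,
with an absolute constant. We use two kinds.
\begin{itemize}
\item The uniform measure on the residues that avoid at most two classes
modulo each prime $p\mid Q$, and at most one if $p=2$. Its coefficient
vanishes unless $q$ is squarefree, and is at most
$\prod_{p\mid q,\,p\ge5}2/(p-2)$.
\item The law of $(c_1t+c_2,\,c_3t^{-1}+c_4)$, where $c_1,c_3$ are units
and $t$ is a uniform unit. Its coefficient is $O(q^{-1/2+o(1)})$, by Weil's
bound for Kloosterman sums \cite[Corollary~11.12]{IK}.
\end{itemize}

Let $\Xi$ be the set of $\xi\in V\cap\Z^d$ with $|\xi|\le\eps^{-2}$ and
$mz\xi\ne0$. By a \emph{row} we mean a row of a point of $\SL_2(\Z)z$. Call
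a row $x$ \emph{free} if $mx\xi$ has order greater than $\eps^{-7d}$ for
every $\xi\in\Xi$.

\emph{Claim 1.} If $x$ is free and $\nu$ is spread, or if $x$ is any row
and $\nu$ is uniform on $\Z/Q$, then
$\nu\{t:\|mtx\|_S\le\eps\}\gg\eps^d$. If $x,x'$ are free and $\nu$ is
spread on $(\Z/Q)^2$, then some $(t,t')$ in its support has
$\|mtx\|_S\le\eps$ and $\|mt'x'\|_S\le\eps$.

Let $\varphi$ be the average of the translates of $\varphi_\eps$ by $S$. It
is $O(\eps^{-d})$ and is supported in $\{\|x\|_S\le\eps\}$. Its Fourier
series consists of the terms of $\varphi_\eps$ with $\xi\in V$. Expand
$\int\varphi(mtx)\,d\nu$, or $\int\varphi(mtx)\varphi(mt'x')\,d\nu$. By
\eqref{E:bump}, frequencies above $\eps^{-2}$ contribute $O(\eps)$. Among
the other terms, those with no frequency in $\Xi$ involve the trivial
character and contribute at least $1$. The rest contribute
$O(\eps^{-2d+7d/3})$ in the free cases, and are nonnegative in the uniform
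case. So the integral is at least $1/2$, and the claim follows.

\emph{Claim 2.} If $x,y$ are the two rows of a point of the orbit, in
either order, and $\nu$ is spread, then
$\nu\{t:y+mtx\text{ is not free}\}=O(\eps^{2d})$.

Fix $\xi\in\Xi$ and let $R$ be the order of $m^2x\xi$. The pair
$(x\xi,(y+mtx)\xi)$ has the same order as $z\xi$, which exceeds
$(m/\eps)^{80d}$. So if $m(y+mtx)\xi$ has order at most $\eps^{-7d}$ for
some $t$, then $R\ge\eps^{-73d}$. By Fourier inversion, $m(y+mtx)\xi$ takes
any given value with probability
\[
O\Big(R^{-1}\sum_{q\mid R}q^{2/3}\Big)=O(R^{-1/4})=O(\eps^{18d}).
\]
There are at most $\eps^{-14d}$ values of small order and $O(\eps^{-2d})$
vectors $\xi$. This proves the claim.

We now choose $a_j=mt_j$. Let $x_0,x_1$ be the rows of $gz$, and define
$x_2,\dots,x_5$ by \eqref{E:rec}. Let $x_8,x_9$ be the rows of $z$, and
define $x_7,x_6$ by running \eqref{E:rec} backwards. Call step $j$
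\emph{small} if $\|a_jx_j\|_S\le\eps$.

By the two claims with uniform $\nu$, choose $t_1$ and $t_8$ so that steps
$1$ and $8$ are small and $x_2,x_7$ are free. The matrix $h=E_1gE_8$ has
the form
\[
h=\begin{pmatrix}\omega&m\beta\\m\gamma&*\end{pmatrix},\qquad
\omega=1+m^2\alpha ,
\]
and multiplication by the $E_j$ preserves this form.

Replacing $h$ by $E_2h$ changes $\gamma$ to $\gamma+t_2\omega$. Since
$\gamma$ and $\omega$ are coprime, the new $\gamma$ is a unit modulo $Q$
provided $t_2$ avoids at most one class modulo each $p\mid Q$. By the
claims, choose such a $t_2$ with step $2$ small and $x_3$ free.

Next, replacing $h$ by $E_3h$ changes $\alpha$ to $\alpha+t_3\gamma$. The
new $\alpha$ and $\omega$ are units modulo $Q$ provided $t_3$ avoids at
most two classes modulo each $p\mid Q$. Only one class is excluded for
$p=2$, because $m$ is even. Choose such a $t_3$ with step $3$ small and
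$x_4$ free.

Now $h=W_3gE_8$. The lower right entry $\sigma$ of $E_4hE_7$ satisfies
\[
\omega(\sigma-1)
=m^2\big((\omega t_4+\gamma)(\omega t_7+\beta)-\alpha\big).
\]
The pairs $(t_4,t_7)$ for which the bracket vanishes modulo $Q$ carry a
spread measure of the second kind. By Claim~1, one of them makes steps $4$
and $7$ small. For this pair $\sigma\equiv1\pmod Q$.

Let $-a_5$ and $-a_6$ be the upper right and lower left entries of
$E_4hE_7$. They are multiples of $m$, and
$E_4hE_7\equiv E_5^{-1}E_6^{-1}\pmod Q$. Hence $W_8g\equiv I\pmod Q$. In
particular the forward recursion reproduces $x_6,\dots,x_9$ modulo $S$.
The distance bound follows because steps $1,2,3,4,7,8$ are small.
\end{proof}

\subsection{Lifting to $\T^d$}
We use a form of Vinogradov's lemma; compare \cite[\S3]{GT}.

\begin{lemma}[Frequent small values force a relation]\label{L:vino}
Let $0<\kappa\le1$, $B\ge2/\kappa$ and $\rho\le\kappa/8$. If
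$\|\alpha+b\beta\|\le\rho$ for at least $\kappa B$ integers $b\in[1,B]$,
then $\|q\beta\|\le32\rho/(\kappa^2B)$ for some $1\le q\le2/\kappa$.
\end{lemma}

\begin{proof}
Two of these integers differ by some $q\le2/\kappa$, so
$\gamma=\|q\beta\|\le2\rho$. Assume $\gamma>0$. Some class modulo $q$
contains at least $\kappa B/q$ of the integers. Along this class,
$\alpha+b\beta$ lifts to a progression of step $\gamma$ in an interval of
length at most $\gamma B/q$. It comes within $\rho$ of at most
$\gamma B/q+2$ integers, each at most $4\rho/\gamma$ times. Thus
$\kappa B/q\le4\rho B/q+8\rho/\gamma$, which gives the bound.
\end{proof}

\begin{lemma}[Many words hit prescribed targets]\label{L:steer}
For each even $M\ge72$ there is $c=c(M,d)$ with the following property. Let
$H\ge c$, and let $Q\ge1$ and $B\ge(QH)^c$ be integers. Suppose $w\in\cZ$
has rows $x_0,x_1$ with $Qx_0,Qx_1\in S$, and
\begin{equation}\label{E:irr}
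\|qw\xi\|>B^{10-M}\qquad
(\xi\in\Z^d\setminus V,\ |\xi|\le H^4,\ 1\le q\le(QH)^c).
\end{equation}
Fix integers $0\le r_j<Q$, with $r_j=0$ for $j\le M-8$. Let $a_j=r_j+Qb_j$,
where $b_1,\dots,b_M$ are independent and uniform in $\{1,\dots,B\}$. The
coset $x_j+S$ does not depend on $b$; fix any point $y_j$ in it. Then, with
probability at least $H^{-3dM}$,
\[
\|x_{j+1}-x_{j-1}\|\le H^{-2}\quad(j\le M-8),\qquad
\|x_{j+1}-y_{j+1}\|\le H^{-2}\quad(M-7\le j\le M).
\]
\end{lemma}

\begin{proof}
Implied constants depend only on $M$ and $d$, and $c$ is chosen after them.
Fix $j\in[M-7,M]$ and $\xi\notin V$ with $|\xi|\le H^4$. We claim that
\begin{equation}\label{E:small}
\Pr\big(\|Qx_j\xi\|\le B^{-1/2}\big)<H^{-4dM}.
\end{equation}

Suppose that $\Pr(\|qx_{i+1}\xi\|\le\rho)\ge\kappa$, with
$\rho\le B^{-1/2}$ and $\kappa\ge H^{-O(1)}$. For a proportion $\kappa/2$
of the prefixes $(b_1,\dots,b_{i-1})$, the conditional probability is at
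least $\kappa/2$. Apply Lemma~\ref{L:vino} in the variable $b_i$ to each of
these prefixes. By the pigeonhole principle, some $q'\le4/\kappa$ satisfies
\[
\Pr\big(\|q'qQx_i\xi\|\le128\rho/(\kappa^2B)\big)\ge\kappa^2/8 .
\]

If \eqref{E:small} fails, iterate this down to $i=1$. We obtain integers
$q_2\mid q_1\le(QH)^{O(1)}$ and a value of $b_1$ for which
\[
\|q_2x_2\xi\|\le H^{O(1)}B^{2-j},\qquad
\|q_1x_1\xi\|\le H^{O(1)}B^{1-j}.
\]
Since $x_0=x_2-a_1x_1$, it follows that
$\|q_1w\xi\|\le(QH)^{O(1)}B^{9-M}$. This contradicts \eqref{E:irr}, and
\eqref{E:small} is proved.

Let $p_j$ be the probability that the first $j$ required inequalities hold.
For $j\le M-8$, Dirichlet's box principle shows that
$\|Qb_jx_j\|\le H^{-2}$ for $\gg H^{-2d}B$ values of $b_j$. So
$p_j\gg H^{-2d}p_{j-1}$.

Let $j\ge M-7$. By \eqref{E:small}, outside a set of prefixes of
probability $H^{-3dM}/2$ we have $\|Qx_j\xi\|>B^{-1/2}$ for all
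$\xi\notin V$ with $|\xi|\le H^4$. For such a prefix, expand the mean over
$b_j$ of $\varphi_{H^{-2}}(x_{j+1}-y_{j+1})$. The terms with $\xi\in V$
contribute at least $1$, since $x_{j+1}-y_{j+1}\in S$. By \eqref{E:bump}
and the bound for a geometric sum, the others contribute
$O(H^{2d}B^{-1/2}+H^{-2})$. So the mean is at least $1/2$, and
\[
p_j\gg H^{-2d}\big(p_{j-1}-H^{-3dM}/2\big).
\]
By induction, $p_j\ge H^{-3dj}$ for all $j\le M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Take $c$ from Lemma~\ref{L:steer}; the constant $C$ is chosen last. Apply
Lemma~\ref{L:reg} with $H^4$ in place of $H$, with $n=mN$ and with $R=L^2$.
We get $U$, $V$, $\tilde z$ and $Q\le H^{O(1)}$. Put
\[
B=\lceil U^{2/M}\rceil,\qquad K=2QB .
\]
Then $B\ge(QH)^c$ and $L\le K^M\le(K+1)^M\le U^3\le L^{6\cdot5^d}$. For
every word with letters in $[1,K]$ and every $0\le j\le M$,
\begin{equation}\label{E:replace}
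\|W_jg(z-\tilde z)\|\le2LU^{-1}\le H^{-2}.
\end{equation}

The modulus $m$ is $\eps$-adapted to $e\tilde z$, and
$\|ge\tilde z-e\tilde z\|\le2\eps$. Apply Lemma~\ref{L:eight} to
$e\tilde z$, and let $r_{M-7},\dots,r_M$ be the residues modulo $Q$ of the
resulting word. Put $r_j=0$ for $j\le M-8$. Every word $a=r+Qb$ with
$b\in\{1,\dots,B\}^M$ has its letters in $m\Z\cap[1,K]$ and satisfies
$W_Mg\equiv I\pmod Q$.

Let $w=g\tilde z$. For $\xi$ and $q$ as in \eqref{E:irr},
Lemma~\ref{L:reg}(b) gives $\|q\tilde z\xi\|\ge1/(2U)$. Hence
\[
\|qw\xi\|\ge\frac1{4LU}\ge\frac{U^{-3/2}}4>B^{10-M},
\]
so Lemma~\ref{L:steer} applies.

It remains to choose the targets. Let $\tilde x_j$ be the top row of
$\tilde z$ for even $j$, and the bottom row for odd $j$.
Lemma~\ref{L:eight} gives $\|e(x_j-\tilde x_j)\|_S\le4\eps$. Since $eS=S$,
we may choose $y_j\in x_j+S$ with $\|e(y_j-\tilde x_j)\|\le4\eps$. For
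$j=M$ and $j=M+1$ we may take $y_j=\tilde x_j$, because
$W_Mg\equiv I\pmod Q$.

Lemma~\ref{L:steer} now gives at least $H^{-3dM}B^M\ge H^{-C}K^M$ words. By
\eqref{E:replace} and $eH^{-2}\le\eps$, they satisfy all the required
estimates.
\end{proof}

\section{Diophantine branch points}\label{S:dioph}

\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose some irrational direction $\theta$ is nonergodic, with invariant
set $A$. By Theorem~\ref{T1}, it is enough to construct a chain.

Put $z=Z/D\bmod1$ and $V=\{\xi\in\Q^d:Z\xi\in\Q^2\}$. Fix a multiple $Q$ of
$D$ such that the rows of $Qz$ lie in $S$. The Diophantine hypothesis gives
\begin{equation}\label{E:dioph}
\|qhz\xi\|\gg|h|^{-1}(q|\xi|)^{-C}\qquad
(h\in\SL_2(\Z),\ \xi\in\Z^d\setminus V,\ q\ge1).
\end{equation}

Let $g_n\in\SL_2(\Z)$ send the convergent vectors $v_n$ and $v_{n+1}$ of
$\theta$ to the horizontal and vertical axes. The rows of $g_nz$ lie in
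finitely many cosets of $S$. So along a subsequence $g_nz\to z^*$, and the
rows of $g_nz-z^*$ lie in $S$. Let $\Omega(\rho)\subset T$ be the union of
the open discs of radius $\rho$ about the columns of $Dz^*$.

We claim that for small $\rho$ and large $n$ in the subsequence, the cover
$g_n\pi$ is disconnected over $T\setminus\Omega(\rho)$. Its horizontal and
vertical leaves that miss $\Omega(\rho)$ form finitely many annuli. Label a
horizontal annulus by whether $f_n>1/2$ on it, and a vertical one by
whether $f_{n+1}>1/2$ on it. Two annuli that meet overlap in a set whose
measure is bounded below independently of $n$. Since $f_n\to1_A$ by
Lemma~\ref{L:leaf}, they have the same label for large $n$.

The annuli lie over the complement of finitely many small squares. The
fundamental group of this complement maps onto that of
$T\setminus\Omega(\rho)$. So if the cover were connected over
$T\setminus\Omega(\rho)$, the union of the annuli would be connected, and
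all labels would agree. Then $\mu(A)$ would be within $O(\rho)+o(1)$ of $0$
or $1$. This proves the claim.

Fix a large $k_0$, and start from $h=g_n$ with $\|hz-z^*\|\le4^{-k_0}$. For
$k=k_0,k_0+1,\dots$, apply Lemma~\ref{L:steer} to $w=hz$ with $M=72$,
$H=2^k$ and all $r_j=0$, taking the rows of $z^*$ as targets. By
\eqref{E:dioph}, we may take $B\le(|h|QH)^{O(1)}$. Choose one of the
resulting words and replace $h$ by $W_Mh$.

Throughout stage $k$ the point stays within $O(4^{-k})$ of $z^*$. As in
Section~\ref{S:chains}, Lemma~\ref{L:slide} identifies the successive
covers outside $\Omega(O(4^{-k}))$. Follow one component through these
identifications. At each step, take the union of its leaves that are
parallel to the shear and miss these discs.

Consecutive sets differ by $O(4^{-k})$ in measure, and their measures tend
to a limit in $(0,1)$. Consecutive directions on $X$ form a basis of
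$\Z^2$. Stage $k$ replaces $\log|h|$ by $O(\log|h|+k)$, so the growth
condition holds. We have constructed a chain.
\end{proof}

\section{Typical surfaces}\label{S:typical}

\subsection{Slit tori}
A \emph{slit torus} in $X$ is a proper subsurface, bounded by two saddle
connections, that is obtained by cutting a flat torus along a segment. It
has two corners of angle $2\pi$, which may lie at the same zero of $X$. It
is a union of triangles of saddle connections, so it persists on nearby
surfaces of the stratum.

\begin{lemma}[Slit tori exist]\label{L:exist}
Every component of a stratum of genus at least two contains a surface with
a slit torus.
\end{lemma}

\begin{proof}
Gluing a cylinder into the slit of a torus gives an example in $\cH(2)$.
By \cite[\S4, Corollary~4 and Lemma~14]{KZ}, every component is reached
from $\cH(2)$ by a sequence of surgeries of two types. The first breaks a
zero of order $m\ge2$ into points of orders $m_1,m_2\ge0$ joined by a short
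saddle connection. The second does the same, then cuts along that saddle
connection and glues in a cylinder. The component reached does not depend
on the initial surface, or on the lengths and angular positions of the
short saddle connections, since these can be varied continuously. So it is
enough to break a zero while keeping a slit torus, with the new saddle
connection outside it.

We recall the construction from \cite[\S8.1]{EMZ}. Let $\Theta=(2m+2)\pi$
be the cone angle, and choose $\psi\in\R/\Theta\Z$. Cut a disc about the
zero into half-discs along the rays at angles $\psi+k\pi$. The two
\emph{special} half-discs begin at $\psi$ and at $\psi+(2m_1+1)\pi$. They
are glued to each other along the new saddle connection, and the remaining
gluings are shifted slightly. The directions at the two new points, other
than those of the new saddle connection, correspond to the open sectors
\[
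\big(\psi,\ \psi+(2m_1+2)\pi\big)\qquad\text{and}\qquad
\big(\psi+(2m_1+1)\pi,\ \psi+\Theta+\pi\big).
\]

A closed sector lies in one of these two unless it contains a special
half-disc. A given corner contains a given special half-disc for a set of
$\psi$ of measure $\pi$. Since $4\pi<\Theta$, we can choose $\psi$ so that
each corner at this zero lies in one of the two open sectors. Move each
such corner to the corresponding new point. If the new saddle connection is
short enough, the triangles of the slit torus persist and do not contain
it. They again form a slit torus.
\end{proof}

\subsection{Shearing along a cylinder}
Let $\nu$ be Lebesgue measure in period coordinates on $\cH$, with no
restriction on the area. Let $\widehat\cH$ be the space of pairs $(X,C)$,
where $C$ is an oriented maximal cylinder of $X$. Give it the measure
$\hat\nu$ lifted from $\nu$. If $w$ is the holonomy of the core curve of
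$C$, put
\[
\Phi_t(X,C)=(\tau_w^tX,\tau_w^tC).
\]

This flow preserves $w$ and the area of $X$. It also preserves $\hat\nu$.
Indeed, in period coordinates that begin with $w$, it fixes the first
coordinate and applies $\tau_w^t$ to each of the others, so its Jacobian is
$1$. By the Siegel--Veech formula \cite{V3,EM}, the mean number of
cylinders of circumference at most $R$ on surfaces of area one is a finite
multiple of $R^2$. Hence, for a fixed compact interval
$\mathcal I\subset(0,\infty)$,
\begin{equation}\label{E:SV}
\hat\nu\{(X,C):\operatorname{area}(X)\in\mathcal I,\ |w|\le R\}=O(R^2).
\end{equation}
The set in \eqref{E:SV} is invariant under the flow.

Averaging over the initial surface is also used in \cite{MS} and \cite{W2}.
Here we move by first return maps. These preserve the distribution of the
surface exactly, so no equidistribution theorem is needed.

\begin{proof}[Proof of Theorem~\ref{T3}]
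By Lemma~\ref{L:exist}, choose a small embedded coordinate ball
$\cO\subset\cH$ on whose closure a slit torus $T(X)$ persists. Let $e,e'$
be a basis of its lattice, chosen so that the slit is $s(\alpha e+e')$ with
$s\ne0$. Rescale so that $T(X)$ has area at least $1$ and its nonzero
lattice vectors have length at least $1$. The ratio of the areas of $T(X)$
and $X$ stays in a compact subset of $(0,1)$.

The two basis curves meet once, and they miss the slit, whose holonomy is
nonzero. So the three relative homology classes are independent. Therefore
$\alpha$ has a bounded density when $X$ is uniform in $\cO$.

Let $p_j/q_j$ be the $j$th convergent of $\alpha(X)$, and put
$w_j(X)=p_je+q_je'$. The cross product of $w_j(X)$ with the slit is
$O(1/q_{j+1})=O(2^{-j/2})$. So for $j\ge j_0$, the leaves of $T(X)$ in the
direction $w_j(X)$ that miss the slit form a cylinder $C_j(X)$ with
\begin{equation}\label{E:fill}
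\mu\big(T(X)\setminus C_j(X)\big)=O(2^{-j/2}).
\end{equation}

Put $Y_j=2^{j^3}$, $B_j=2^{j^4}$ and $K_j=B_jY_j^8$. Partition $\cO$
according to the value of $p_j/q_j$, and embed each piece in $\widehat\cH$
by $X\mapsto(X,C_j(X))$. By \eqref{E:SV} and Poincar\'e recurrence, the
first return map of $\Phi_{Y_j^3}$ to each piece is defined almost
everywhere and preserves measure. Together these maps give a
$\nu$-preserving map $R_j:\cO\to\cO$.

By Kac's formula, the time of the $b$th return has integral $O(bq_j^2)$
over a piece. Summing over the pieces, its integral over
$\{|w_j|\le Y_j\}$ is $O(bY_j^4)$.

Choose $X=X_{j_0-1}$ uniformly in $\cO$, and choose the $b_j$ independently
and uniformly in $\{1,\dots,B_j\}$. For $j\ge j_0$ put
\[
w_j=w_j(X_{j-1}),\qquad
X_j=R_j^{b_j}X_{j-1}=\tau_{w_j}^{t_j}X_{j-1},
\]
where $t_j/Y_j^3$ is the time of the $b_j$th return. Each $X_j$ is uniform
in $\cO$.

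The mean of $\log q_j$ is $O(j)$, by comparison with the Gauss measure. So
Markov's inequality gives
\[
\Pr(|w_j|>Y_{j-1})=O(j^{-2}),\qquad
\Pr(|w_j|\le Y_{j-1},\ t_j>K_j)=O(Y_j^{-1}).
\]
For large $j_0$, with probability at least $1/2$ none of these events
occurs. Assume this is so.

Since $R_j$ preserves the pieces and the shear fixes $w_j$, we have
$w_j=w_j(X_j)$. Thus $w_j$ and $w_{j+1}$ form a basis of the lattice of
$T(X_j)$, and their angle is at least $Y_j^{-2}$. Hence
$(w_j,t_j)_{j\ge j_0}$ is an itinerary. The set
\[
A_j=h_{j-1}^{-1}C_j(X_{j-1})=h_j^{-1}C_j(X_j)
\]
is a cylinder of $X$ in the direction $u_j$. By \eqref{E:fill}, both $A_j$
and $A_{j+1}$ fill $h_j^{-1}T(X_j)$ up to measure $O(2^{-j/2})$. So the
itinerary is good.

By Fubini's theorem, there is a set of $X\in\cO$ of positive measure for
which this happens with positive probability in $(b_j)$. For fixed $X$, the
prefix $(t_{j_0},\dots,t_j)$ determines $(b_{j_0},\dots,b_j)$ and
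$w_{j+1}$. Its probability is at most
\[
\prod_{i=j_0}^jB_i^{-1}=\Lambda_{j+1}^{-1+o(1)}.
\]
Proposition~\ref{P:dim} and Masur's upper bound give $\Hdim\NE(X)=1/2$ for
these $X$.

Finally, the dimension is invariant under $\mathrm{GL}_2^+(\R)$, and
$\SL_2(\R)$ acts ergodically on the surfaces of area one in $\cH$
\cite{Ma1,V2}. So the dimension is $1/2$ almost everywhere.
\end{proof}

\begin{thebibliography}{CHM}

\bibitem[AC]{AC} J. Athreya and J. Chaika, The Hausdorff dimension of
non-uniquely ergodic directions in $\cH(2)$ is almost everywhere $1/2$,
\emph{Geom. Topol.} \textbf{19} (2015), 3537--3563.

\bibitem[CM]{CM} J. Chaika and H. Masur, The set of non-uniquely ergodic
$d$-IETs has Hausdorff codimension $1/2$, \emph{Invent. Math.}
\textbf{222} (2020), 749--832.

\bibitem[Ch]{Ch} Y. Cheung, Hausdorff dimension of the set of nonergodic
directions, with an appendix by M. Boshernitzan, \emph{Ann. of Math.}
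\textbf{158} (2003), 661--678.

\bibitem[CE]{CE} Y. Cheung and A. Eskin, Slow divergence and unique
ergodicity, arXiv:0711.0240.

\bibitem[CHM]{CHM} Y. Cheung, P. Hubert, and H. Masur, Dichotomy for the
Hausdorff dimension of the set of nonergodic directions,
\emph{Invent. Math.} \textbf{183} (2011), 337--383.

\bibitem[EM]{EM} A. Eskin and H. Masur, Asymptotic formulas on flat
surfaces, \emph{Ergodic Theory Dynam. Systems} \textbf{21} (2001),
443--478.

\bibitem[EMZ]{EMZ} A. Eskin, H. Masur, and A. Zorich, Moduli spaces of
Abelian differentials: the principal boundary, counting problems, and the
Siegel--Veech constants, \emph{Publ. Math. IH\'ES} \textbf{97} (2003),
61--179.

\bibitem[GT]{GT} B. Green and T. Tao, The quantitative behaviour of
polynomial orbits on nilmanifolds, \emph{Ann. of Math.} \textbf{175}
(2012), 465--540.

\bibitem[GP]{GP} M. Guenais and F. Parreau, Valeurs propres de
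transformations li\'ees aux rotations irrationnelles et aux fonctions en
escalier, arXiv:math/0605250.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc., Providence, RI, 2004.

\bibitem[JOR]{JOR} R. Jones, I. Ostrovskii, and J. Rosenblatt, Square
functions in ergodic theory, \emph{Ergodic Theory Dynam. Systems}
\textbf{16} (1996), 267--305.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur, and J. Smillie, Ergodicity of
billiard flows and quadratic differentials, \emph{Ann. of Math.}
\textbf{124} (1986), 293--311.

\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, Connected components of the
moduli spaces of Abelian differentials with prescribed singularities,
\emph{Invent. Math.} \textbf{153} (2003), 631--678.

\bibitem[Ma1]{Ma1} H. Masur, Interval exchange transformations and measured
foliations, \emph{Ann. of Math.} \textbf{115} (1982), 169--200.

\bibitem[Ma2]{Ma2} H. Masur, Hausdorff dimension of the set of nonergodic
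foliations of a quadratic differential, \emph{Duke Math. J.} \textbf{66}
(1992), 387--442.

\bibitem[MS]{MS} H. Masur and J. Smillie, Hausdorff dimension of sets of
nonergodic measured foliations, \emph{Ann. of Math.} \textbf{134} (1991),
455--543.

\bibitem[V1]{V1} W. Veech, Strict ergodicity in zero dimensional dynamical
systems and the Kronecker--Weyl theorem mod $2$,
\emph{Trans. Amer. Math. Soc.} \textbf{140} (1969), 1--33.

\bibitem[V2]{V2} W. Veech, Gauss measures for transformations on the space
of interval exchange maps, \emph{Ann. of Math.} \textbf{115} (1982),
201--242.

\bibitem[V3]{V3} W. Veech, Siegel measures, \emph{Ann. of Math.}
\textbf{148} (1998), 895--944.

\bibitem[W1]{W1} Y. Wei, Dichotomy for the Hausdorff dimension of
nonergodic directions on translation surfaces,
\emph{Ergodic Theory Dynam. Systems} \textbf{46} (2026), 1323--1364.

\bibitem[W2]{W2} Y. Wei, Hausdorff dimension of nonergodic directions in
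higher genus via effective equidistribution, arXiv:2611.07833.

\bibitem[WY]{WY} Y. Wei and P. Yang, Hausdorff dimension of non-uniquely
ergodic directions in eigenform loci, arXiv:2607.24181.

\end{thebibliography}
\end{document}
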